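\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\GL}{GL}

\title[Non-vanishing in short families of quadratic twists]{Non-vanishing of $L$-functions in short families\\ of quadratic twists over function fields}
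\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study quadratic twists of an $L$-function over a function field by characters whose conductor is much smaller than its own. For an irreducible Galois representation of conductor $N$, we prove that all but an arbitrarily small proportion of the twists of conductor about $N^{A/\log q}$ are non-zero at the central point, unless the root number forces a zero. Here $A$ depends only on that proportion and on the $2$-adic monodromy. For Artin representations and elliptic curves, this gives the bound $N^\epsilon$ conjectured by Hoffstein and Kontorovich once $q$ is large. For representations of $2$-groups we obtain that bound for every odd $q$.

The proof extends Smith's method to Selmer groups whose rank is proportional to the logarithm of the size of the family.
\end{abstract}
\maketitle

\section{Introduction}
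An $L$-function should rarely vanish at the central point unless its functional equation makes it do so. Quadratic twists are the standard test of this expectation. Over $\Q$, Soundararajan \cite{So} proved non-vanishing for $7/8$ of a family of quadratic Dirichlet $L$-functions. Over $\fq(T)$ infinitely many of these vanish \cite{Li}, but more than $94\%$ do not \cite{Ru,BF}, and Ellenberg, Li and Shusterman \cite{ELS} obtained a proportion tending to one with $q$. Recently Koymans, Pagano and Shusterman \cite{KPS} reached $100\%$ for imaginary characters and $q\equiv1\bmod8$, by adapting the $2$-adic method of Smith \cite{Sm}. Shen \cite{Sh} then did the same for the quadratic characters of any fixed function field of odd characteristic.

In these results the object being twisted stays fixed. Far less is known when its conductor $N$ grows with the family. Hoffstein and Kontorovich \cite{HK} found non-vanishing quadratic twists of conductor $\ll N^{1/2+\epsilon}$ on $\GL(1)$, $\ll N^{1+\epsilon}$ on $\GL(2)$ and, under a further hypothesis, $\ll N^{2+\epsilon}$ on $\GL(3)$. They conjectured that $N^\epsilon$ always suffices; see \cite{Du} for conditional progress. The same question of uniformity is the main obstacle in the work of Ahlquist \cite{A} on $D_4$-quartic function fields, where one twists over a quadratic field $K$ of growing discriminant. By averaging over $K$, and changing the base field when $K$ is too large, he proves non-vanishing for $77\%$ of that family.

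We prove non-vanishing in families as short as those in the conjecture, with no averaging over the object being twisted. Throughout, $q$ is odd and $K$ is a function field of genus $g_K$ with constant field $\fq$. For a representation $\rho$ of $G_K$ with conductor $\ff$, put
\[
n=2+g_K+\deg\ff,\qquad N=q^n.
\]
For even $m$, let $\cX(m)$ be the set of quadratic characters of $G_K$ whose conductor has degree $m$ and is coprime to $\ff$.

\begin{theorem}\label{artin}
Let $G$ be a finite group and $\delta>0$. There is a constant $A=A(G,\delta)$ with the following property. Let $q$ and $K$ be arbitrary, let $\rho$ be an irreducible Artin representation of $G_K$ with image isomorphic to $G$, and let $m\geq A(1+n/\log q)$ be even. Then, for all but at most $\delta\#\cX(m)$ characters $\chi\in\cX(m)$,
\[
\operatorname*{ord}_{s=1/2}L(s,\rho\otimes\chi)=
\begin{cases}1,&\text{if $\rho$ is symplectic and $\rho\otimes\chi$ has root number $-1$,}\\0,&\text{otherwise.}\end{cases}
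\]
If $G$ is a $2$-group and $[K:\fq(T)]\leq2$, the same holds for all even $m\geq An/\log n$.
\end{theorem}

The first range begins at twists of norm $q^AN^{A/\log q}$. For large $n$ this is below $N^\epsilon$ as soon as $q$ is large in terms of $\epsilon$, $G$ and $\delta$. The second range begins at $N^{o(1)}$ for every odd $q$. The theorem goes beyond \cite{KPS,Sh} even for trivial $\rho$, since $K$ may vary. For example, it applies to each quadratic field $K$ separately once $m\geq\epsilon g_K$ and $g_K$ is large. By \cite[Proposition 1.4 and Lemma 3.1]{A}, one by-product is that the proportion in Ahlquist's theorem is $100\%$.

\begin{theorem}\label{elliptic}
For $\delta>0$ there is $A=A(\delta)$ with the following property. Let $q$ be coprime to $6$, let $E/\fq(T)$ be a non-isotrivial elliptic curve, and let $m\geq A(1+n/\log q)$ be even. For all but at most $\delta\#\cX(m)$ characters $\chi\in\cX(m)$, either $L(E^\chi,1)\neq0$, or $E^\chi$ has root number $-1$ and $2^\infty$-Selmer corank one. If $\ff$ is not twice a divisor, each root number occurs for at least a third of the $\chi$. If $E$ has a rational point of order two, all of this holds for even $m\geq An/\log n$.
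\end{theorem}

Both results come from one theorem. Fix $\overline{\Q}_2\simeq\mathbb{C}$. Let $\rho$ be a continuous irreducible $\overline{\Q}_2$-representation of $G_K$, finitely ramified and pure of weight zero. By \cite{La}, this includes every cuspidal $L$-function on a general linear group with central character of finite order. Call $\chi$ \emph{generic} in either of the following cases:
\begin{itemize}
\item $L(1/2,\rho\otimes\chi)\neq0$;
\item $\rho$ is symplectic, $\rho\otimes\chi$ has root number $-1$, and the Frobenius eigenspace accounting for the central zero is a line.
\end{itemize}

Let $\rho(1/2)$ be the twist of $\rho$ by the constant field character sending geometric Frobenius to $q^{-1/2}$. Let $V$ be an irreducible $\Q_2$-constituent of $\rho(1/2)$, and $V^\vee=\mathrm{Hom}(V,\Q_2(1))$. Let $R\subset\End(V)\times\End(V^\vee)$ be the $\Z_2$-span of the image of $G_K$. The pair $(V,R)$, up to linear isomorphism, is the \emph{type} of $\rho$. Let $K_0$ be the field cut out by the action of $G_K$ on $R/4R$ and $\mu_4$. Writing $\gon K$ for the gonality, put
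\[
\kappa=\dim_{\mathbb{F}_2}\Pic^0(K_0)[2]+\#\operatorname{supp}\ff+\sqrt{g_K\gon K}+\log n.
\]

\begin{theorem}\label{main}
For every type and every $\delta>0$ there is a constant $A$ such that, for all $q$, $K$ and $\rho$ of that type, and all even $m\geq A(1+\kappa/\log q)$, at most $\delta\#\cX(m)$ characters in $\cX(m)$ fail to be generic.
\end{theorem}

No hypothesis is made on $\rho$ modulo $2$. We always have $\kappa\ll n$, so the bound is polynomial in the conductor in every rank and for every odd $q$.

\begin{remark}
For small $q$ and general $\rho$ we do not reach $N^\epsilon$. Over $\fq(T)$, Theorem \ref{main} reduces that bound to the estimate $\#\Pic^0(K_0)[2]=N^{o(1)}$, which is the usual conjecture on torsion in class groups.
\end{remark}

The rank of the relevant $2$-Selmer group can be of order $\kappa$. Its Cassels--Tate pairings then have about $\kappa^2$ entries, whereas our family may have only $e^{O(\kappa)}$ members, so the pairings cannot be equidistributed. We therefore use only first moments. These may be exponentially large. We bound them in terms of an explicit weight, and show that a non-generic twist exceeds this weight by a much larger factor than the average does.

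\subsection{Outline}
Section \ref{prelim} turns a central zero into a supply of cocycles. Section \ref{counting} divides the family into products of sets of primes, and Section \ref{cubes} gives a criterion for cancellation on such products. Section \ref{small} bounds the average number of cocycles modulo a fixed power of $2$. Section \ref{large} finds how this average grows with the power, using a reciprocity law (Proposition \ref{recip}) that covers diagonal and off-diagonal pairings together. The theorems are deduced in Section \ref{final}.

Summing pairings over cubes of twists is Smith's idea \cite{Sm}. The repeated use of Cauchy--Schwarz is as in \cite{KPS}, where it is attributed to Koymans and Smith. Free cocycles with test elements, and a second round of Cauchy--Schwarz, appear in \cite{Sh}. That a diagonal pairing calls for a cube of one dimension less was discovered in \cite{KPS}. Our treatment of it is closer to the use of theta groups by Morgan and Smith \cite{MS}. Our weight is analogous to the Tamagawa ratios of \cite{KS}.

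\subsection{Conventions}
Implied constants depend only on the type unless indicated, and never on $q$, $K$ or $\rho$. We write $\E$ for an average, $\mu=\Q_2/\Z_2(1)$, and $\ee(\theta)=\exp(2\pi i\theta)$ for $\theta\in\Q_2/\Z_2$. All cochains are continuous. A place $p$ has norm $|p|$ and a chosen decomposition group $\Gamma_p$, containing a Frobenius element $\sigma_p$ and a generator $\tau_p$ of tame inertia. Lattices are stable under $R$.

\section{Preliminaries}\label{prelim}
\subsection{Central zeros and cohomology}
Let $D=\End_R(V)$. Put $r=2$ if $V$ has a non-zero invariant bilinear form with values in $\Q_2(1)$ and all such forms are antisymmetric. Otherwise put $r=1$. Let $W=V^r$ and $\nu=\dim_{\Q_2}\End_R(W)$, and let $\alpha$ be the dimension of the space of antisymmetric invariant forms on $W$. The space of all invariant forms on $W$ is either zero, or has dimension $\nu$ and contains a non-zero symmetric form. Hence
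\begin{equation}\label{gap}
\alpha<\nu.
\end{equation}

In this section $\chi\in\cX(m)$ is fixed and all Galois actions are twisted by it. In particular, some element acts as $-1$. Let $\Sigma$ be a finite set of places containing those ramified in $\rho$ or $\chi$, and let $\Pi$ be the Galois group of the maximal extension unramified outside $\Sigma$.

\begin{lemma}\label{zero}
All local cohomology groups of $V$ and $V^\vee$ vanish. If $\dim_DH^1(\Pi,V)<r$, then $\chi$ is generic.
\end{lemma}
\begin{proof}
Both modules are pure of weight $-1$, so their inertia invariants have weights $\leq-1$ by \cite[1.8.1]{De}. The local $H^0$ therefore vanish. Local duality and the Euler characteristic formula give the first claim.

Let $\mathrm{Fr}$ denote Frobenius on the first cohomology of the complete geometric curve, with coefficients in the middle extension of $\rho(1/2)\otimes\chi$. By the trace formula, the central value vanishes exactly when $\ker(\mathrm{Fr}-1)\neq0$. By Hochschild--Serre and the first claim, this kernel is $H^1(\Pi,\rho(1/2)\otimes\chi)$. This settles the case $r=1$.

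If $r=2$, every element of $D$ is self-adjoint, so $D$ is a field and $\rho(1/2)=V\otimes_D\overline{\Q}_2$ is symplectic. The kernel then has dimension at most one. As $\mathrm{Fr}$ is orthogonal, the root number is $\det(-\mathrm{Fr})=(-1)^{\dim\ker(\mathrm{Fr}-1)}$.
\end{proof}

The values of a cocycle span an $R$-module, which we call its \emph{span}.

\begin{lemma}\label{supply}
There are a constant $c$ and a finite set $\mathcal{L}$ of lattices in $W$, representing every isomorphism class, with the following property. If $\chi$ is not generic, $\Lambda\in\mathcal{L}$ and $j\geq1$, then there are $\gg2^{\nu j}$ classes in $H^1(\Pi,\Lambda)$ with distinct images in $H^1(\Pi,W/2^{j-1}\Lambda)$, such that every $W$-valued cocycle cohomologous to one of them has span containing $2^c\Lambda$.
\end{lemma}
\begin{proof}
Let $R'$ be a maximal order containing the image of $R$ in $\End(V)$, and choose $c_0$ so that this image contains $2^{c_0}R'$. Let $U_0\subset V$ be an $R'$-lattice. Its endomorphism ring $\mathcal{O}$ is the maximal order of $D$. By Morita equivalence, the finitely generated $R'$-submodules of $W$ are the $U_0\otimes_{\mathcal O}P$ with $P\subset D^r$ a free $\mathcal{O}$-module. Thus every lattice is isomorphic to one between $U_0^r$ and $2^{-c_0}U_0^r$. These form $\mathcal{L}$, and we take $c=2c_0$.

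By Lemma \ref{zero}, the image of $H^1(\Pi,U_0)$ in $H^1(\Pi,V)$ is $\mathcal{O}$-free of rank at least $r$. Let $u=(u_1,\dots,u_r)$ lift part of a basis. If a cocycle cohomologous to $u$ has values in $U_0\otimes P$, then $P\supset\mathcal{O}^r$. So its span contains $2^{c_0}U_0^r\supset2^c\Lambda$. The same applies to $gu$ for every $g\in\GL_r(\mathcal{O})$. Finally, if $gu$ and $g'u$ agree in $H^1(\Pi,W/2^{j-1}\Lambda)$, then $g\equiv g'\bmod2^{j-1-c_0}$.
\end{proof}

\subsection{Framed cocycles}
Let $U\subset W$ be a lattice and $U^\vee\subset W^\vee$ its dual. A \emph{framed cocycle} is a cocycle $v:\Pi\to W/U$ together with \emph{framings} $f_p\in W/U$, for $p\in\Sigma$, such that $v(g)=f_p-gf_p$ on $\Gamma_p$. The group $W/U$ acts freely on framed cocycles by translation. The quotient $H(U)$ is the compactly supported $H^1$ of $W/U$.

Let $\xi$ be a framed cocycle and $w:\Pi\to W^\vee/U^\vee$ a cocycle. Lift $v$ to a $W$-valued cochain $\tilde v$, and let $v_p$ be the coboundary on $\Gamma_p$ defined by a lift of $f_p$. Since $H^3(\Pi,\mu)=0$, there is a cochain $\eta$ with $d\eta=w\cup d\tilde v$. The Poitou--Tate pairing is
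\begin{equation}\label{pairing}
[\xi,w]=\sum_{p\in\Sigma}\inv_p\big(\eta+w\cup(\tilde v-v_p)\big)\in\Q_2/\Z_2.
\end{equation}
It is bilinear and depends only on the two classes. We may enlarge $\Sigma$ in this formula, taking for $v_p$ any unramified cocycle lifting $v$ at a new place. If $w$ vanishes on $\Gamma_p$, the term at $p$ does not involve $v_p$. The formula then makes sense, and is independent of $\tilde v$, even when $v$ has no framing at $p$.

\begin{lemma}\label{lift}
Let $\xi$ be a framed cocycle for $W/U$.
\begin{enumerate}
\item If $U'\subset U$ and $Z=U/U'$, the number of framed cocycles for $W/U'$ above $\xi$ is $\sum_{w\in Z^1(\Pi,Z^\vee)}\ee([\xi,w])$, where $Z^\vee=U'^\vee/U^\vee$.
\item The number of classes in $H(2^iU)$ above the class of $\xi$ is the sum of $\ee([\xi,w])$ over $w\in H^1(\Pi,W^\vee/U^\vee)[2^i]$.
\item The sum of $\ee([\xi,w])$ over all choices of $f_p$ is zero unless $w$ is trivial in $H^1(\Gamma_p,W^\vee/U^\vee)$.
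\end{enumerate}
\end{lemma}
\begin{proof}
The sequence $0\to H^1_c(Z)\to H(U')\to H(U)\to H^2_c(Z)$ is exact. The group $H^i_c(Z)$ is dual to $H^{3-i}(\Pi,Z^\vee)$, and $Z^\vee$ has Euler characteristic one; see \cite[Chapter II, \S\S2--3]{Mi}. So the number of classes above that of $\xi$ is
\[
\frac{1}{\#H^0(\Pi,Z^\vee)}\sum_{w\in H^1(\Pi,Z^\vee)}\ee([\xi,w]).
\]
Multiplying by $\#Z$ gives (1). For $U'=2^iU$, the group $H^1(\Pi,Z^\vee)$ maps onto the group in (2) with kernel of order $\#H^0(\Pi,Z^\vee)$. Part (3) is local duality, since $H^0(\Gamma_p,W/U)\simeq H^1(\Gamma_p,U)$ by Lemma \ref{zero}.
\end{proof}

\section{Counting quadratic characters}\label{counting}
We shall choose an integer $t$ in terms of $\delta$, then a constant $A_1$, and finally $A$. From now on $m\geq A(1+\kappa/\log q)$. The extension $K_0/K$ has bounded degree, and its upper ramification breaks are bounded by the Swan conductors of $V$. The conductor-discriminant formula gives $g_{K_0}\ll n$. Since $\gon K\leq g_K+1$, it follows that $\gon K\ll\kappa\ll n$.

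\subsection{Large primes in the conductor}
Call $d\in[m/A_1,m/4]$ \emph{good} for $\chi$ if the conductor of $\chi$ contains exactly one prime of degree $d$, and this prime splits completely in $K_0$.

\begin{lemma}\label{good}
If $A_1$ and then $A$ are large enough, all but $\frac\delta2\#\cX(m)$ characters have at least $t$ good degrees.
\end{lemma}
\begin{proof}
A squarefree divisor is a conductor exactly when its class lies in $2\Pic(K)$, and every conductor belongs to the same number of characters. We detect this condition with the $e^{O(\kappa)}$ characters $\psi$ of $\Pic(K)/2$. Let $\mathfrak{d}$ be a sum of at most two distinct primes outside $\ff$, with degrees in the given range. To count conductors containing $\mathfrak{d}$ we need the coefficient of $u^{m-\deg\mathfrak d}$ in
\[
\frac{L(u,\psi)}{\zeta_K(u^2)}\prod_{p\mid\ff\mathfrak d}\big(1+\psi(p)u^{\deg p}\big)^{-1}.
\]
The $j$th power sum of the inverse zeros of $L(u,\psi)$ is $\ll\min(g_Kq^{j/2},q^j\gon K)$. Hence the logarithm of its numerator is $O(\sqrt{g_K\gon K})$ for $|u|\leq q^{-3/4}$. Shift the contour to that circle. The two geometrically trivial $\psi$ give equal residues, and the count is proportional to
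\[
C_0\,q^{m-\deg\mathfrak d}\prod_{p\mid\mathfrak d}(1+|p|^{-1})^{-1}+O\big(e^{O(\kappa)}q^{3(m-\deg\mathfrak d)/4}\big),
\]
where $C_0\geq e^{-O(\kappa)}$ does not depend on $\mathfrak d$. So $\mathfrak d$ occurs with probability $(1+o(1))q^{-\deg\mathfrak d}$ as $A\to\infty$.

By Chebotarev's theorem, $\sum1/|p|\gg\log A_1$ over the split primes in the range. Chebyshev's inequality gives $t$ such primes in the conductor outside a proportion $O(1/\log A_1)+o(1)$. Two primes of the same degree in the range occur with probability $O(A_1/m)$.
\end{proof}

\subsection{Grids}
Fix $O(\kappa)$ places of degree $O(1+\log n/\log q)$ that generate $\Pic(K)/2$; they exist by Weil's bound. Let $\chi$ have at least $t$ good degrees, and let $p_1,\dots,p_t$ be its primes with the $t$ smallest ones. Let $S$ consist of the fixed places, the support of $\ff$, and the other primes in the conductor of $\chi$.

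For primes outside $S$, write $p\sim p'$ if they have the same degree and the same Frobenius in the maximal multiquadratic extension unramified outside $S$. For distinct $p\sim p'$, class field theory gives a quadratic character $\chi_{p,p'}$ ramified exactly at $p,p'$ and trivial on the decomposition groups at $S$. It is unique because $S$ generates $\Pic(K)/2$. Put $\chi_{p,p}=1$. Let $X_i$ be the set of $p\sim p_i$ that split completely in $K_0$. We call $X=X_1\times\dots\times X_t$ a \emph{grid}, and write
\[
\chi_x=\chi\prod_i\chi_{p_i,x_i}\quad(x\in X),\qquad \cP=\bigcup_iX_i,\qquad s=\kappa+\#S.
\]
The grids partition the characters with at least $t$ good degrees. If we fix some coordinates and add them to $S$, the relation $\sim$ becomes finer, and $X$ is partitioned into \emph{subgrids} in the other coordinates. All constructions below apply to subgrids too.

The conductor contains at most $\min(m,\,m/j+4q^j\gon K)$ primes for every $j$. Therefore $s=o(m\log q)$ as $A\to\infty$, uniformly in $q$. A quantity is \emph{negligible} if it is
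\[
O_t\big(e^{Cs}m^Cq^{-m/(CA_1)}\big)
\]
for some $C$ depending only on the type and $t$. Negligible quantities tend to zero uniformly as $A\to\infty$, and a sum of $e^{O_t(s)}$ of them is negligible. Chebotarev's theorem gives $\#X_i\geq e^{-O(s)}|p_i|/m$, so $1/\#X_i$ is negligible.

Let $\Gamma$ be the Galois group over $K$ of the maximal pro-$2$ extension of $K_0$ unramified outside $S\cup\cP$, and let $\Gamma_0$ be the subgroup fixing $K_0$. All our cocycles factor through $\Gamma$. A function $\psi:\Gamma\to\mathbb{C}$ with $|\psi|\leq1$ \emph{oscillates under $z$} if $z\in\Gamma_0\cap[\Gamma,\Gamma]$ and $\psi(zg)=-\psi(g)$ for all $g$.

\begin{lemma}\label{cheb}
The decomposition groups at $\cP$ can be chosen so that the following holds. Let $\psi$ oscillate and factor through a quotient of order $O_t(1)$ that is ramified at no more than $4t$ primes of $\cP$. Then $\E_{p\in X'_i}\psi(\sigma_p)$ is negligible for every factor $X'_i$ of every subgrid.
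\end{lemma}
\begin{proof}
Conjugate the triples $(\Gamma_p,\sigma_p,\tau_p)$ by independent Haar-random elements. The expected average is that of a class function. Apply Chebotarev's theorem, with Weil's error term, to the compositum of the field of $\psi$ and the fields defining $X'_i$. This has degree $e^{O_t(s)}$ and genus at most $e^{O_t(s)}m$. The main term vanishes, since $z$ acts trivially on $K_0$ and on every abelian extension of $K$.

By Hoeffding's inequality, the frequency with which $\sigma_p$ has a given image differs from its mean by more than $(\#X_i')^{-1/3}$ with probability at most $2\exp(-2(\#X_i')^{1/3})$. There are only $e^{O_t(s)}q^{O_t(m)}$ choices of subgrid and quotient, because each relevant Galois group with restricted ramification has $O_t(s)$ generators. A union bound finishes the proof.
\end{proof}

\section{Cocycles on cubes}\label{cubes}
In this section $X$ is a subgrid with $k$ coordinates.

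\subsection{Generators and relations}
Lift $O(s)$ generators of the maximal quotient of $\Gamma$ unramified at $\cP$ to elements $\gamma_j$. Together with the $\tau_p$, for $p\in\cP$, they generate $\Gamma$ modulo the Frattini subgroup of $\Gamma_0$, and hence generate $\Gamma$. Take the free profinite group on these symbols and replace the preimage of $\Gamma_0$ by its maximal pro-$2$ quotient $F_0$. Call the result $F$. Lift each $\sigma_p$ to $F$, and put $r_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-|p|}$ for $p\in\cP$.

\begin{lemma}\label{relations}
The kernel of $F\to\Gamma$ is normally generated by the $r_p$ and $O(s)$ further elements.
\end{lemma}
\begin{proof}
Call the kernel $F_1$. With coefficients in $\mathbb{F}_2$, we have an exact sequence
\[
0\to H^1(\Gamma_0)\to H^1(F_0)\to H^1(F_1)^{F_0}\to H^2(\Gamma_0).
\]
We must show that the elements of the third group that kill all conjugates of the $r_p$ form a space of dimension $O(s)$. By Schreier's formula, $\dim H^1(F_0)=[K_0:K]\#\cP+O(s)$. By the unit theorem, $\dim H^1(\Gamma_0)\geq[K_0:K]\#\cP$. The images of our elements in $H^2(\Gamma_0)$ are locally trivial above $\cP$. This group embeds in the \'etale $H^2$ of the ring of $(S\cup\cP)$-integers of $K_0$, where the Kummer sequence shows that such classes span a space of dimension $O(s)$.
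\end{proof}

The \emph{test elements} are these further relations, together with lifts to $F$ of generators for the images of the $\Gamma_p$ with $p\in S$. Each such image needs $O(1)$ generators, so there are $O(s)$ test elements.

\begin{lemma}\label{embed}
If a homomorphism from $\Gamma$ to a finite group lifts everywhere locally to a central extension by $\Z/2$, then it lifts on $\Gamma$. The lifts of the images of the $\tau_p$, for $p\in\cP$, can be prescribed.
\end{lemma}
\begin{proof}
The obstruction is a locally trivial Brauer class, so a lift to $G_K$ exists. Since $S$ generates $\Pic(K)/2$, each $p\notin S$ is the only ramified prime outside $S$ of some quadratic character. Multiply the lift by a suitable product of these.
\end{proof}

\subsection{Free cocycles}
A \emph{seed} in a lattice $\Lambda$ is a choice of values $u(\gamma_j)\in\Lambda$. For $x\in X$ it determines a unique cocycle $u_x:F\to\Lambda$, for the action twisted by $\chi_x$, that vanishes on every $\tau_p$. We have $u_x(r_p)=2u_x(\sigma_p)$ if $p$ is a coordinate of $x$, and $u_x(r_p)=0$ otherwise.

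Two points $x,x'\in X$ that differ in every coordinate span a \emph{cube}. Its vertices are the $x^\eps$, for $\eps\in\{0,1\}^k$, where $x^\eps_i$ is $x_i$ or $x_i'$ according as $\eps_i$ is $0$ or $1$. Write $\chi_{x_i,x_i'}=(-1)^{c_i}$, and put
\[
\cB=\Z_2[h_1,\dots,h_k]/(h_i^2-1),\qquad e_i=h_i-1.
\]
An element $u=\sum_Ie^Iu_I$ of $\Lambda\otimes\cB$ has a \emph{value} $u(\eps)$ at each vertex, obtained by setting $h_i=(-1)^{\eps_i}$. With $\pm$ standing for $(-1)^{\eps_1+\dots+\eps_k}$,
\begin{equation}\label{diff}
\sum_{\operatorname{supp}\eps\subset I}\pm u(\eps)=2^{|I|}u_I.
\end{equation}
Let $g$ act on $\Lambda\otimes\cB$ by its action at $x$, multiplied by $\prod h_i^{c_i(g)}$. The seed defines a cocycle $u:F\to\Lambda\otimes\cB$ whose values are the $u_{x^\eps}$. Here $\tau_{x_i'}$ acts as $h_i$ and $\tau_{x_i}$ as $-h_i$.

When working on a cube, we take $\Sigma=S\cup\{x_i,x_i':i\leq k\}$ and divide $F$ and $\Gamma$ by the other $\tau_p$. A continuous section $\Gamma\to F$ then turns $u$ into a cochain on $\Pi$.

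The \emph{defect} of $u_x$ is the list of its values on the test elements modulo $2^k\Lambda$ and on the $\sigma_{x_i}$ modulo $2^{k-1}\Lambda$. There are $e^{O_t(s)}$ possible defects. Applying \eqref{diff} to the cube and to its faces gives the following fact.
\begin{equation}\label{closed}
\text{If all vertices other than $x'$ have the same defect, then $x'$ has it too.}
\end{equation}
If $2^k\Lambda\subset U\subset\Lambda$, the defect determines whether $u_x$ modulo $U$ descends to $\Gamma$ and admits given framings at $S$. If $2^{k-1}\Lambda\subset U$, it also determines whether this cocycle vanishes on the $\Gamma_{x_i}$.

\subsection{A criterion for cancellation}
For $\phi:X\to\mathbb{C}$, let $\phi^\square(x,x')$ be the product of the $\phi(x^\eps)$, conjugated at the odd vertices. Write $\bar x=(x'_1,\dots,x'_{k-1})$.

\begin{lemma}\label{CS}
Let $|\phi|\leq1$. Suppose that there are functions $\psi_{x,\bar x}$ on $\Gamma$ such that:
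\begin{enumerate}
\item $\phi^\square(x,x')=\psi_{x,\bar x}(\sigma_{x_k'})$ on every cube whose vertices other than $x'$ lie in the support of $\phi$;
\item $\psi_{x,\bar x}$ factors through a quotient of order $O_t(1)$, unramified at all primes of $\cP$ except the $x_i,x_i'$ with $i<k$;
\item $\psi_{x,\bar x}$ oscillates under an element $z$ that lies in the normal closure of $\tau_{x_i'}$ for each $i<k$.
\end{enumerate}
Then $\E_x\phi(x)$ is negligible.
\end{lemma}
\begin{proof}
By $k$ applications of Cauchy--Schwarz, $|\E\phi|^{2^k}\leq\E_{x,x'}\phi^\square(x,x')$. Pairs with a common coordinate contribute negligibly. Fix $x$. Then $\phi^\square(x,x')$ is $\psi_{x,\bar x}(\sigma_{x_k'})$ times a product of indicator functions, each independent of some coordinate of $x'$. Another $k-1$ applications remove those that involve $x_k'$. They bound the $2^{k-1}$th power of the absolute value of the average over $x'$ by
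\[
\E_{\bar x,\bar x'}\Big|\E_{p\in X_k}\prod_{\eps\in\{0,1\}^{k-1}}\psi_{x,\bar x^\eps}(\sigma_p)\Big|,
\]
with conjugation at the odd vertices. Outside a negligible set, $x_i$, $\bar x_i$ and $\bar x'_i$ are distinct for every $i<k$. The element $z$ for $\bar x$ then changes the sign of the factor $\eps=0$ and, by (2), fixes all the others. Now apply Lemma \ref{cheb}.
\end{proof}

\section{The first moment: small levels}\label{small}
Let $X$ be a grid. For $x\in X$ we use Section \ref{prelim} with $\chi_x$ and $\Sigma=S\cup\{x_i\}$. For lattices $U\subset\Lambda$ in $W$, let $H_x(\Lambda,U)\subset H(U)$ be the group of classes having a representative with values in $\Lambda/U$. Each class has $[\Lambda:U]\,\#H^0(\Pi,W/\Lambda)$ such representatives. The last group is killed by $2$, so this number does not depend on $x$. Our weight is
\[
\cE_x=\max_\Lambda\#H_x(\Lambda,2\Lambda).
\]
The maximum is attained on $\mathcal{L}$.

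\begin{lemma}\label{weight}
\begin{enumerate}
\item For every lattice $\Lambda$, we have $\prod_{p\in S}\#H^0(\Gamma_p,W/\Lambda)\ll\cE_x$.
\item On a subgrid with $k$ coordinates, $\cE_x\asymp_k\cE_{x'}$.
\item The grid is a disjoint union of $e^{O_t(s)}$ \emph{cells} on which every $\#H_x(\Lambda,2\Lambda)$ is constant. Each cell is defined by conditions involving at most two coordinates at a time.
\end{enumerate}
\end{lemma}
\begin{proof}
The number of framed cocycles with values in $\Lambda/2\Lambda$ is $\prod_{p\in\Sigma}\#H^0(\Gamma_p,W/2\Lambda)$ times the number of cocycles in $\Lambda/2\Lambda$ that admit framings. This gives (1). Neither the module $\Lambda/2\Lambda$ nor the conditions at $S$ depend on $x$. Allowing ramification and imposing conditions at $k$ primes changes the count by a bounded factor, which gives (2).

For (3), a cocycle in $\Lambda/2\Lambda$ is determined by its values on the $\gamma_j$ and $\tau_{x_i}$. The conditions on it involve only these values, its values on the test elements and the $\sigma_{x_i}$, and the signs $\chi_x(\sigma_{x_i})$. So it suffices to record the signs $\chi(\sigma_{x_i})$ and $\chi_{p_l,x_l}(\sigma_{x_i})$, together with the Fox derivatives in $R/2R$ of the test elements and the $\sigma_{x_i}$ with respect to the $\gamma_j$ and $\tau_{x_l}$. Only $O_t(s)$ of these data depend on $x$, each through at most two coordinates.
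\end{proof}

\begin{prop}\label{bottom}
If $2^j\Lambda\subset U\subset\Lambda$ and $t\geq j$, then $\E_x\,\#H_x(\Lambda,U)/\cE_x\ll_j1$, up to a negligible error.
\end{prop}
\begin{proof}
We use induction on $[\Lambda:U]$. If $2\Lambda\subset U$, then $H_x(\Lambda,U)\subset H_x(\frac12U,U)$ and we are done. Otherwise let $k\geq1$ be maximal with $2^k\Lambda\not\subset U$. Put $U_1=U+2^k\Lambda$ and $Z=U_1/U$, so that $2Z=0$. We work on a subgrid with $k$ coordinates, where $\cE_x$ is constant up to a bounded factor. In this proof, constants may depend on $j$.

\emph{Step 1: reduction to a character sum.} At the cost of a bounded factor, count only framed cocycles $v$ with all $f_{x_i}=0$. Call $v$ \emph{full} if it maps $\Gamma_0$ onto $\Lambda/(2\Lambda+U)$. By inflation-restriction, the number that are not full is $\ll\sum\#H_x(\Lambda',U)$, summed over $U\subset\Lambda'\subsetneq\Lambda$. The induction hypothesis covers these.

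Let $\mathcal{W}_x$ be the group of cocycles in $Z^\vee$ that vanish on every $\Gamma_{x_i}$. It has bounded index in $Z^1(\Pi,Z^\vee)$. By Lemma \ref{lift}(1), the number of full $v$ is
\begin{equation}\label{stepone}
\ll\sum_\xi\sum_{w\in\mathcal{W}_x}\ee([\xi,w]).
\end{equation}
The inner sum is non-negative. So we may let $\xi$ run over all full cocycles $v$ in $\Lambda/U_1$ with $v(\tau_{x_i})=0$, framed only at $S$.

Put $\bar v=2^kv$, a cocycle in $Z$ with $\bar v(\Gamma_0)=Z$. Only $O(1)$ cocycles $w$ satisfy
\begin{equation}\label{symm}
\langle w(g),\bar v(g')\rangle=\langle w(g'),\bar v(g)\rangle\qquad\text{for all }g,g'\in\Gamma_0,
\end{equation}
since such a $w$ is determined by boundedly many of its values. They contribute $O(\#H_x(\Lambda,U_1))$ to \eqref{stepone}, which is again covered by induction. By Lemma \ref{lift}(3), we may assume that the remaining $w$ are trivial in $H^1(\Gamma_p,W^\vee/U_1^\vee)$ for $p\in S$.

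Fix a seed in $\Lambda$ lifting $v$, its defect, the framings at $S$, and the cocycle $w$. Both $\bar v$ and $w$ are now independent of $x$. Lift $w$ to a seed in $U^\vee$, and form its free cocycle at $(x_1,\dots,x_{k-1},p_k)$ for one fixed $p_k\in X_k$. Fix also the values modulo $2^kU^\vee$ of this cocycle on the test elements and on $\sigma_{x_1},\dots,\sigma_{x_{k-1}}$. By Lemma \ref{weight}(1), there are $\ll e^{O(s)}\cE_x$ choices in all. Let $\phi(x)=\ee([\xi,w])$ for those $x$ compatible with a given choice, and $\phi(x)=0$ otherwise. It remains to check the hypotheses of Lemma \ref{CS}.

\emph{Step 2: the sum over a cube.} Consider a cube in the support of $\phi$. Let $\cB'$ be the algebra generated by $h_1,\dots,h_{k-1}$, and put $e'=e_1\cdots e_{k-1}$. Pair $M=Z\otimes\cB'$ with $M^\vee=Z^\vee\otimes\cB'$ by taking the coefficient of $e'$. Write the cochain $2^ku$ modulo $U$ as $v_0+e_kv_1$, with $v_0,v_1$ valued in $M$. All values of $du$ lie in $U_1$, so \eqref{diff} gives
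\[
dv_0=0,\qquad dv_1+c_k\cup v_0=e'\sum_\eps du(\eps).
\]
In the same way, on $\Gamma_p$ with $p\in S$ we have $v_0=2^kv_p$ and $v_1=e'\sum_\eps(u(\eps)-v_p)$.

The seed of $w$ gives a cocycle $w_0:F\to M^\vee$ with constant term $w$. By the values fixed in Step 1 and \eqref{diff}, its other coefficients vanish on the test elements, and $w_0(r_p)=e_iw_0(\sigma_p)=0$ for $p\in\{x_i,x_i'\}$ with $i<k$. It kills the other $r_p$ trivially. Thus $w_0$ descends to $\Gamma$, and equals $w$ on $\Gamma_p$ for $p\in S$.

The class of $w_0\cup v_0$ is the obstruction to lifting $(w_0,v_0)$ to the Heisenberg group $M^\vee\times M\times\mathbb{F}_2$. It is locally trivial at $p\in S$: for $k\geq2$ the cocycle itself vanishes there, and for $k=1$ we use that $2v_p$ is a cocycle in $U_1$ and $w$ is locally trivial. At $p\in\cP$, the element $\tau_p$ fixes $(w_0(\sigma_p),v_0(\sigma_p),0)$, which gives a local lift. By Lemma \ref{embed} there is $y:\Gamma\to\mathbb{F}_2$ with $dy=w_0\cup v_0$ and all $y(\tau_p)=0$. We choose $y$ to depend only on $x$ and $\bar x$.

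The pointwise product $c_kw_0$ has coboundary $c_k\cup w_0+w_0\cup c_k$. Hence
\[
\eta=w_0\cup v_1+c_k\cup y+(c_kw_0)\cup v_0\qquad\text{satisfies}\qquad d\eta=w\cup\sum_\eps du(\eps).
\]
We use $\eta$ to add up \eqref{pairing} over the vertices. At $p\in S$ we have $c_k=0$, and the formula for $v_1$ shows that the local term is zero.

At $p\in\{x_i,x_i'\}$ the cocycle $w$ vanishes, so $\eta$ involves $v_1$ only modulo $e'Z$. It is therefore inflated from a quotient of $\Gamma_p$ in which $\tau_p^2=1$. As $|p|\equiv1\bmod4$, its invariant in $\mathbb{F}_2$ is $\eta(\sigma_p,\tau_p)+\eta(\tau_p,\sigma_p)=c_k(\tau_p)y(\sigma_p)$. We conclude that
\begin{equation}\label{cubesum}
\phi^\square(x,x')=(-1)^{y(\sigma_{x_k})+y(\sigma_{x_k'})}.
\end{equation}

\emph{Step 3: oscillation.} Put $\psi_{x,\bar x}(g)=\mathbf{1}_{w(g)=0}\,(-1)^{y(\sigma_{x_k})+y(g)}$, or zero if there is no cube as above. By \eqref{closed}, if the other vertices lie in the support of $\phi$, then $x'$ does so exactly when $w(\sigma_{x_k'})=0$. Thus (1) and (2) of Lemma \ref{CS} hold.

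Choose $g,g'\in\Gamma_0$ violating \eqref{symm}. After multiplying them by suitable $\tau_{x_i'}$, they lie in the kernel of each $c_i$ with $i<k$, so they map into the Heisenberg group. A commutator with $\tau_{x_i'}$ multiplies the first two coordinates by $e_i$. Hence
\[
z=[g,[\tau_{x_1'},[\dots,[\tau_{x'_{k-1}},g']\dots]]]
\]
maps to the central element $\langle w(g),\bar v(g')\rangle+\langle w(g'),\bar v(g)\rangle\neq0$. This proves (3).
\end{proof}

\section{The first moment: large levels}\label{large}
Proposition \ref{bottom} loses a constant factor at each power of $2$, because of the $w$ satisfying \eqref{symm}. To find the true rate of growth we must show that symmetric pairs oscillate too.

\subsection{A reciprocity law}
Let $U\subset W$ be a lattice and $J=U\oplus U^\vee$. On $W\oplus W^\vee$ we have the symmetric form
\[
b\big((v,w),(v',w')\big)=\langle w,v'\rangle+\langle w',v\rangle,
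\]
which is even on $J$.

\begin{prop}\label{recip}
Let $X$ be a subgrid with $k\geq3$ coordinates. Let $\Omega\supset J$ be a lattice such that $2^{k-2}\Omega\subset J$ and $b(\Omega,\Omega)$ generates $2^{-k-1}\Z_2(1)$. Fix a seed that generates $\Omega/J$, framings at $S$, and a cell. Let $Y$ be the set of $x$ in the cell for which $u_x$ modulo $J$ descends to a cocycle $(v,w)$ on $\Gamma$ that has these framings and vanishes on every $\Gamma_{x_i}$. Then $\E_x\mathbf{1}_Y(x)\ee([v,w])$ is negligible.
\end{prop}
\begin{proof}
We may also fix the defect. By \eqref{closed}, and since $k\geq3$, a cube lies in $Y$ as soon as its vertices other than $x'$ do. Consider such a cube. We shall prove \eqref{cubesum} for $\phi=\mathbf{1}_Y\ee([v,w])$ and a suitable $y$.

\emph{Step 1: forms.} Let $\cB'$ be generated by $h_1,\dots,h_{k-1}$, and $\cB''$ by $h_2,\dots,h_{k-1}$. Put $M=\Omega\otimes\cB'$. Define forms $b'$ on $M$ and $b''$ on $\Omega\otimes\cB''$ by
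\[
b'(l,l')=4\sum_\eps\pm b(l(\eps),l'(\eps)),\qquad b''(l,l')=8\sum_\eps\pm b(l(\eps),l'(\eps)),
\]
summing over the cube of the algebra concerned. By \eqref{diff}, each is the top coefficient of $2^{k+1}b$, so both are integral. They are even, because $b''(l,l)=\sum_h2^{k+1}b(l_h,l_{hh_2\cdots h_{k-1}})$ for $l=\sum_h l_hh$, and likewise for $b'$.

Write $l\in M$ as $l^\flat+e_1l^\sharp$ with $l^\flat,l^\sharp\in\Omega\otimes\cB''$. Define, modulo $2$,
\[
\beta(l,l')=b''(l^\flat,l'^\sharp),\qquad Q(l)=\tfrac12b''(l^\flat,l^\flat).
\]
Then, modulo $2$,
\begin{equation}\label{beta}
\begin{gathered}
\beta(l,l')+\beta(l',l)=b'(l,l'),\qquad\beta(l,l)=\tfrac12b'(l,l),\\
\beta(h_1l,h_1l')-\beta(l,l')=Q(l+l')-Q(l)-Q(l').
\end{gathered}
\end{equation}
Put
\begin{gather*}
M_0=J\otimes\cB'+2M,\qquad M_1=J\otimes\cB'+\{l\in M:\text{all values lie in }2^{k-1}\Omega\},\\
\cJ=J\otimes\cB+\{u\in\Omega\otimes\cB:\text{all values lie in }2^k\Omega\}.
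\end{gather*}
Write elements of $\Omega\otimes\cB$ as $u=u_0+e_ku_1$ with $u_0,u_1\in M$. The following facts come directly from the definitions and \eqref{diff}.
\begin{enumerate}
\item[(a)] If $l,l'$ have all values in $J$, then $4\mid b'(l,l')$ and $8\mid b'(l,l)$. If $l$ has values in $J$ on one of the faces $\eps_1=0$, $\eps_1=1$, then $Q(l)=0$.
\item[(b)] For $l\in M_0$ we have $\beta(l,\cdot)=\beta(\cdot,l)=0$ and $Q(l)=0$. For $l\in M_1$ we have $\beta(l,\cdot)=0$, and all values of $l$ lie in $J$.
\item[(c)] If $j\in\cJ$, then $j_0\in M_0\cap M_1$ and $j_1\in M_1$.
\end{enumerate}
Since the defect is constant on the cube, $u$ modulo $\cJ$ descends to $\Gamma$. For $p\in S$, its restriction to $\Gamma_p$ lifts to the $\Omega$-valued coboundary $u_p$ of a lift of the framing.

\emph{Step 2: a theta group.} Writing $u(\eps)=(v_\eps,w_\eps)$, put $\lambda(u,u')=\sum\pm\langle w_\eps,v'_\eps\rangle\in\Q_2(1)$. This form is invariant, and
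\begin{equation}\label{lambda}
\lambda(u,u')+\lambda(u',u)=\tfrac12b'(u_0,u_1')+\tfrac12b'(u_1,u_0')-b'(u_1,u_1').
\end{equation}
Define $\mu$-valued functions
\[
\Phi(u,u')=\tfrac12\lambda(u,u')+\tfrac14b'(u_0,u_1')+\tfrac12\beta(u_1,u_1'),\qquad
\vartheta(u)=\tfrac18b'(u_0,u_0)+\tfrac12\beta(u_1,u_0).
\]
Let $\mathcal{K}=(\Omega\otimes\cB)\times\mathbb{F}_2\times\mu$, with group law
\[
(u,y,\zeta)(u',y',\zeta')=\big(u+u',\;y+y'+\beta(u_0,u_0'),\;\zeta+\zeta'+\Phi(u,u')\big).
\]
The Galois action at $x$ and the elements $h_2,\dots,h_{k-1}$ act on $\mathcal{K}$ coordinatewise. Put
\begin{align*}
h_1(u,y,\zeta)&=\big(h_1u,\;y+Q(u_0),\;\zeta+\tfrac12Q(u_1)\big),\\
h_k(u,y,\zeta)&=\big(h_ku,\;y,\;\zeta+\tfrac12y+\vartheta(u)\big).
\end{align*}
Here $h_ku=u_0+e_k(u_0-u_1)$. From \eqref{beta} we obtain
\begin{gather*}
\Phi(h_ku,h_ku')-\Phi(u,u')=\vartheta(u+u')-\vartheta(u)-\vartheta(u')+\tfrac12\beta(u_0,u_0'),\\
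\vartheta(u)+\vartheta(h_ku)=0,\qquad
\vartheta(h_1u)-\vartheta(u)=\tfrac12\big(Q(u_0+u_1)-Q(u_0)-Q(u_1)\big).
\end{gather*}
With \eqref{beta}, these show that $h_1$ and $h_k$ are commuting automorphisms of order two. They commute with the coordinatewise actions. Let $\mathcal{A}$ be the product of $\langle h_1,\dots,h_k\rangle$ with the image of $\Gamma$ acting on $\Omega$ and $\mu$, and put $\mathcal{G}=\mathcal{K}\rtimes\mathcal{A}$.

By \eqref{lambda},
\[
\Phi(u,u')-\Phi(u',u)=\lambda(u,u')-\tfrac12b'(u_1,u_0')\quad\text{in }\mu.
\]
By (b) and (c), this equals $\lambda(u,u')$ when $u'\in\cJ$. The form $\lambda$ is divisible by $2^k$ on $J\otimes\cB$, and hence by $2$ on $\cJ$. So (a)--(c) show that $\Phi$ and $\vartheta$ vanish on $\cJ$, and that $Q(j_0)=Q(j_1)=0$ for $j\in\cJ$. Therefore $\mathcal{N}=\{(j,0,\zeta):j\in\cJ\}$ is a normal subgroup of $\mathcal{G}$ isomorphic to $\cJ\times\mu$. Conjugation by an element with first coordinate $u$ and linear part $g\in\mathcal{A}$ is
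\begin{equation}\label{conj}
(j,\zeta)\mapsto\big(gj,\;g\zeta+\lambda(u,gj)\big).
\end{equation}

\emph{Step 3: the function $y$.} The pairs $(u_0\bmod M_0,\,y)$ form a finite quotient $\mathcal{H}$ of $\mathcal{K}$, which is a central extension of $M/M_0$. The cocycle $u_0$ modulo $M_0$ lifts locally to $\mathcal{H}$. At $p\in S$ this holds because $\beta$ vanishes on $\Omega\times\Omega$ and $c_1$ vanishes on $\Gamma_p$. At $p\in\{x_i,x_i'\}$, the element $u(\sigma_p)$ has values in $J$ on the \emph{ramified face}, meaning the vertices of which $p$ is a coordinate. By (a), $\tau_p$ then fixes $(u_0(\sigma_p),0)\in\mathcal{H}$.

Lemma \ref{embed} gives a cocycle $(u_0,y):\Gamma\to\mathcal{H}$ with all $y(\tau_p)=0$, which we choose to depend only on $x$ and $\bar x$. Now $u$ and $y$ define a homomorphism $\Pi\to\mathcal{G}/\mathcal{N}$.

\emph{Step 4: the sum over the cube.} Lift this homomorphism to $\mathcal{G}$ as a map of sets. The obstruction cocycle has the form $(du,\theta)$, and \eqref{conj} gives $d\theta=-\lambda(u\cup du)$. So $\eta=-\theta$ computes the alternating sum of \eqref{pairing} over the vertices. Changing the lift on $\Gamma_p$, so that its first coordinate changes by $-j$, changes $-\theta$ by $\lambda(u\cup j)$ and a coboundary. Thus the term at $p$ is $-\inv_p\theta'$, where $\theta'$ comes from any local lift whose first coordinate gives the local cocycles required in \eqref{pairing}. Nothing is required at a vertex where $w$ vanishes on $\Gamma_p$.

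For $p\in S$, the lift $(u_p,y,0)$ is a homomorphism, so the term is zero.

Let $p\in\{x_i,x_i'\}$, and put $\mathbf{u}=u(\sigma_p)$. Lift $\tau_p$ to its linear part $\tau=\pm h_i$, and $\sigma_p$ to the element $\hat\sigma$ with coordinates $(\mathbf{u},y(\sigma_p),0)$. Then lift $\tau_p^a\sigma_p^{a'}$ to $\tau^a\hat\sigma^{a'}$. Off the ramified face this gives unramified cocycles, as required. By \eqref{conj}, the elements of $\cJ$ supported on the ramified face form a subgroup normalised by $\tau$ and $\hat\sigma$. Dividing by it leaves an extension by $\mu$, whose invariant is the last coordinate of $\hat\sigma\tau\hat\sigma^{-1}\tau^{-|p|}$. Writing $\tau(\mathbf{u},y(\sigma_p),0)=(\tau\mathbf{u},y(\sigma_p),\zeta)$ and $j=\mathbf{u}-\tau\mathbf{u}\in\cJ$, this coordinate is
\[
-\zeta-\Phi(j,\tau\mathbf{u}).
\]
It will have order at most two, so no normalisation of the invariant is needed. On the ramified face $j=2\mathbf{u}$ and $\tau\mathbf{u}=-\mathbf{u}$, with $\mathbf{u}$ valued in $J$. Elsewhere $j=0$. Hence $\frac12\lambda(j,\tau\mathbf{u})=0$ in $\mu$. By (b) and (c) we also have $\beta(j_1,\cdot)=0$, so that $\Phi(j,\tau\mathbf{u})=\frac14b'(j_0,(\tau\mathbf{u})_1)$.

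If $i<k$, then on the ramified face $\mathbf{u}$ is constant modulo $2^{k-1}\Omega$. So $\mathbf{u}_1$ has values in $2^{k-2}\Omega\subset J$ there. It follows that $\Phi(j,\tau\mathbf{u})=0$, and $\zeta=0$ by (a).

If $i=k$, then $\zeta=\frac12y(\sigma_p)+\vartheta(\mathbf{u})$. Let $l\in M_1$ be the restriction of $\mathbf{u}$ to the ramified face. As $\mathbf{u}_0\equiv l\bmod2$, fact (b) gives $\beta(\mathbf{u}_1,\mathbf{u}_0)=b'(l,\mathbf{u}_1)$ modulo $2$. There are two cases.
\begin{itemize}
\item For $p=x_k'$ we have $\mathbf{u}_0=l+2\mathbf{u}_1$ and $j_0=0$. Then $\Phi(j,\tau\mathbf{u})=0$ and $\vartheta(\mathbf{u})=\frac18b'(l,l)+b'(l,\mathbf{u}_1)+\frac12b'(\mathbf{u}_1,\mathbf{u}_1)=0$.
\item For $p=x_k$ we have $\mathbf{u}_0=l$, $j_0=2l$ and $(\tau\mathbf{u})_1=\mathbf{u}_1-l$. Then $\vartheta(\mathbf{u})$ and $\Phi(j,\tau\mathbf{u})$ both equal $\frac12b'(l,\mathbf{u}_1)$, and they cancel.
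\end{itemize}
In both cases the local term is $\frac12y(\sigma_p)$. This proves \eqref{cubesum}.

\emph{Step 5: oscillation.} The values of $u_x$ span $\Omega$ modulo $J$, and $2^{k+1}b(J,\Omega)$ is divisible by $2$. So there are $g,g'$ for which $2^{k+1}b(u_x(g),u_x(g'))$ is odd. The commutator $[\tau_{x_i'},g]$ maps into $\mathcal{H}$, with first coordinate $e_iu_0(g)$. Hence
\[
z=\big[[\tau_{x_1'},g],\;[\tau_{x_2'},[\dots,[\tau_{x_{k-1}'},g']\dots]]\big]
\]
maps to the central element $b'(e_1u_0(g),e_2\cdots e_{k-1}u_0(g'))$, which is non-zero modulo $2$. Lemma \ref{CS} now applies with $\psi_{x,\bar x}=(-1)^{y(\sigma_{x_k})+y}$.
\end{proof}

\subsection{Doubling the level}
Fix a cell $\mathcal{C}$ of the grid and $\Lambda\in\mathcal{L}$. For $j>c$, call a class in $H_x(\Lambda,2^j\Lambda)$ \emph{large} if the span of every representative contains $2^c\Lambda/2^j\Lambda$. Let $N_j(x)$ be the number of large classes. By Nakayama's lemma, a class in $H(2^j\Lambda)$ is counted by $N_j(x)$ exactly when its image in $H(2^{c+1}\Lambda)$ is counted by $N_{c+1}(x)$.

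\begin{prop}\label{top}
There is a constant $c_3>c$ such that, for $a\geq c_3$ and $t$ large in terms of $a$,
\[
\E_x\mathbf{1}_{\mathcal C}(x)\frac{N_{2a}(x)}{\cE_x}\ll2^{\alpha a}\,\E_x\mathbf{1}_{\mathcal C}(x)\frac{N_{a+c_3}(x)}{\cE_x},
\]
up to a negligible error. The implied constant does not depend on $a$ or $t$.
\end{prop}
\begin{proof}
Put $U=2^a\Lambda$ and $J=U\oplus U^\vee$. Let $\cS$ be the group of locally trivial classes in $H^1(\Pi,W^\vee/U^\vee)$. By Lemma \ref{lift}(2) and (3),
\begin{equation}\label{expand}
N_{a+i}(x)=\sum_\xi\sum_{w\in\cS[2^i]}\ee([\xi,w]),
\end{equation}
where $\xi$ runs over the large classes in $H_x(\Lambda,U)$. Take $i=a$, and represent $(\xi,w)$ by a cocycle $(v,w)$ with values in $2^{-a}J/J$.

Let $\Gamma^x$ be the kernel of the action on $2^{-a-1}J/J$. On $\Gamma^x$, the pair $(v,w)$ is a homomorphism that does not depend on the representatives. A cocycle vanishing on $\tau=\tau_{x_1}$ takes the value $-2v(g)$ at $[\tau,g]\in\Gamma^x$. Since $\xi$ is large, it follows that $v(\Gamma^x)\supset2^{c_1}\Lambda/U$, where $c_1=c+1$.

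Let $\mathfrak{A}\simeq\Z_2^\alpha$ be the group of antisymmetric $R$-linear maps $U\to U^\vee$. It is the solution set of a linear system that, after rescaling, does not depend on $a$. So there is a constant $c_2$ such that every solution modulo $2^l$ agrees modulo $2^{l-c_2}$ with an element of $\mathfrak{A}$. Put $c_3=2c_1+c_2+3$, and define the subgroup
\[
\mathcal{D}(\xi)=\{w\in\cS[2^a]:2^{c_3}w=\varphi\circ v\text{ on }\Gamma^x\text{ for some }\varphi\in\mathfrak{A}\}.
\]

\emph{The terms with $w\in\mathcal{D}(\xi)$.} There are at most $2^{\alpha a}$ maps $\varphi\circ v$. If $2^{c_3}w$ vanishes on $\Gamma^x$, its class comes from $H^1(\Gamma/\Gamma^x,2^{-a}U^\vee/U^\vee)$. This group has bounded order. Indeed, it is killed by $2$ because $-1$ is central, and closed subgroups of a fixed $\GL_d(\Z_2)$ have boundedly many generators \cite{DDMS}. So $\cS[2^{c_3}]$ has index $O(2^{\alpha a})$ in $\mathcal{D}(\xi)$. By \eqref{expand}, these terms contribute $O(2^{\alpha a}N_{a+c_3}(x))$.

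\emph{The other terms.} We claim that $w\in\mathcal{D}(\xi)$ whenever $2^{a+3}b$ is integral on the image of $\Gamma^x$. Rescale $v,w$ to homomorphisms $v',w'$ from $\Gamma^x$ to $U/2^aU$ and $U^\vee/2^aU^\vee$. The assumption reads
\[
\langle w'(g),v'(g')\rangle+\langle w'(g'),v'(g)\rangle\equiv0\bmod2^{a-3}.
\]
Put $l=a-3-c_1$. If $v'(g)=0$, then $w'(g)\equiv0\bmod2^l$. So the rule $\varphi(\upsilon)=w'(g)$, where $v'(g)=2^{c_1}\upsilon$, defines an antisymmetric $R$-linear map modulo $2^l$. Replacing it by an element of $\mathfrak{A}$, we obtain $2^{c_1}w'\equiv\varphi\circ v'\bmod2^{l-c_2}$. Multiplication by $2^{c_1+c_2+3}$ proves the claim.

Now sum over framed representatives $(v,w)$ with values in $2^{-a}J/J$, instead of over classes. This multiplies the sum by a factor that does not depend on $x$ and is at least $P=\prod_{p\in S}\#H^0(\Gamma_p,W^\vee/U^\vee)$. The framings at $x_1,\dots,x_t$ lie in $2^{-a-1}J/J$. Fix them. As $t$ is large, $2a+1$ of them are equal, and we translate so that these are zero.

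Let $\Omega/J$ be the span of the translated cocycle, and let $b(\Omega,\Omega)$ generate $2^{-k-1}\Z_2(1)$. We have $2^{a+1}\Omega\subset J$. With the claim, this gives $a+3\leq k\leq2a+1$ when $w\notin\mathcal{D}(\xi)$. For each such $k$, pass to subgrids in $k$ of the coordinates with zero framing. Fix the seed modulo $J$ and the remaining framings. By Lemma \ref{weight}(1), there are at most $e^{O_t(s)}P\cE_x$ choices.

The image of $\Gamma$ in the group of affine maps contains the reflection in the origin. So it is determined by the seed, whatever the signs $\chi_x(\gamma_j)$ are. This image determines $\Omega$, whether the cocycle had values in $2^{-a}J/J$ before translation, whether $\xi$ is large, and whether $w\in\mathcal{D}(\xi)$. The average belonging to each choice is therefore of the form in Proposition \ref{recip}. Since $\cE_x$ is constant on $\mathcal{C}$, dividing by $P\cE_x$ leaves a negligible total.
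\end{proof}

\section{Non-vanishing}\label{final}
\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{good}, it suffices to show that $\chi_x$ is generic outside a proportion $\delta/2$ of each grid. On each cell choose $\Lambda\in\mathcal{L}$ with $\#H_x(\Lambda,2\Lambda)=\cE_x$, and use it to define $N_j(x)$.

Suppose that $\chi_x$ is not generic and $j\geq c+2$. The classes of Lemma \ref{supply} admit framings by Lemma \ref{zero}. They give $\gg2^{\nu j}$ large classes that are distinct modulo $H_x(2^{j-1}\Lambda,2^j\Lambda)$. This subgroup has order $\cE_x$, by scaling, and translation by it preserves largeness. Thus
\begin{equation}\label{lower}
N_j(x)\gg2^{\nu j}\cE_x.
\end{equation}

Put $j_i=2c_3+2^i$, so that $j_{i+1}=2(j_i-c_3)$. Apply Proposition \ref{top} with $a=j_0-c_3,\dots,j_{i-1}-c_3$ and sum over the cells. Then apply Proposition \ref{bottom} at level $j_0$ to each $\Lambda\in\mathcal{L}$. For $j=j_i$, and $t$ large in terms of $j$, we obtain
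\[
\E_x\,N_j(x)/\cE_x\ll j^{O(1)}2^{\alpha j}
\]
up to a negligible error. By \eqref{lower} and \eqref{gap}, the proportion of non-generic $\chi_x$ is $\ll j^{O(1)}2^{-j}$, up to a negligible error. Choose $j$ so that the first quantity is below $\delta/4$. Then choose $t$, $A_1$ and $A$, in that order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{artin}]
The character used to form $\rho(1/2)$ has square equal to a scalar in $\Z_2^\times$, and $q$ lies in one of four square classes of $\Z_2^\times$. So the type is determined by this class, a representation of $G$, and a subgroup of $G\times\Z/2$. Only finitely many types occur, whatever $q$ and $K$ are. Frobenius is semisimple on the cohomology of a curve, so a generic $\chi$ has the stated order of vanishing. As $\kappa\ll n$, the first assertion follows.

For the second, the image of $G_K$ in $R^\times$ is a pro-$2$ group. A divisor of degree $O(n)$ on $\fq(T)$ contains $O(n\log q/\log n)$ places. Hence $K_0$ has bounded degree in the maximal pro-$2$ extension of $\fq(T)$ unramified outside that many places. The Galois group of this extension has $O(n\log q/\log n)$ generators. By Schreier's formula, the same bound holds for the $2$-rank of $\Pic^0(K_0)$. Since $\gon K\leq2$, we get $\kappa/\log q\ll n/\log n$.
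\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}]
Here $V\simeq V^\vee$ is the rational Tate module, and $\dim H^1(\Pi,V)$ is the $2^\infty$-Selmer corank of $E^\chi$. The modular curves attached to the geometric image of Galois are dominated by $\mathbb{P}^1$. Only finitely many congruence subgroups have genus zero \cite{Den}. So $R$ has bounded index in $M_2(\Z_2)$, and there are finitely many types. If $E$ has a point of order two, the image is a pro-$2$ group, and $\kappa$ is bounded as in the previous proof.

The root number of $E^\chi$ is that of $E$ times $\chi(\ff)$. If $\deg\ff$ is odd, multiplication by the constant quadratic character exchanges the two signs. Otherwise, quadratic reciprocity identifies $\chi(\ff)$ with the value at the conductor of $\chi$ of a ramified quadratic character whose conductor divides $\ff$. The contour estimate in Lemma \ref{good} bounds its average by $e^{O(\kappa+\sqrt n)}q^{-m/4}$, which is small in both ranges.
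\end{proof}

\end{document}
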